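\documentclass[a4paper,10pt]{article}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\capa}{cap}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bc}{\mathbf{c}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{\Large\bfseries The optimal weak Poincar\'e inequality for Brownian bridges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
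We prove that the Brownian bridge to a point, or to a submanifold, of any closed simply connected Riemannian manifold satisfies a weak Poincar\'e inequality with rate $\exp[C\sqrt{\log(1/s)}]$. This order is attained by an open and dense set of metrics in the $C^0$ topology. As the duration of the bridge tends to zero, the best constant, suitably normalized, converges to the asymptotic depth of the local minima of the length functional. Consequently the Ornstein--Uhlenbeck semigroup always converges to equilibrium at the rate $\exp[-c\log^2t]$, and generically at no faster order.
\end{abstract}

\section*{Introduction}

Thompson \cite{Th} introduced the Brownian bridge to a submanifold with the aim of carrying over to it the analysis of path and loop spaces, and of relating that analysis to geometry. A basic question in this programme is whether a Poincar\'e inequality holds and, when it does not, what takes its place. We answer the second part for all closed simply connected manifolds. The results are new already for the based loop space.

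Suppose that $M$ is a closed, connected and simply connected Riemannian manifold of dimension $m\geq2$, with heat kernel $p_t$ for $\frac12\triangle$. Suppose that $N$ is a closed connected embedded submanifold of dimension $n\in\{0,\ldots,m-1\}$. Fix $x\in M$ and $T>0$. Let $\Omega$ be the space of continuous paths on $[0,T]$ from $x$ to $N$, with the uniform distance $d_\infty$. It carries the bridge measure
\[
\mu:=\frac{1}{p_T(x,N)}\int_N p_T(x,y)\,\mathbb{P}^{x,y;T}\,d\vol_N(y),\qquad p_T(x,N):=\int_Np_T(x,y)\,d\vol_N(y),
\]
where $\mathbb{P}^{x,y;T}$ is pinned Wiener measure. Let $D$ be the Cameron--Martin gradient and set $\E(F):=\int|DF|^2d\mu$. For $s>0$ denote by $\alpha(s)\in[0,\infty]$ the least constant such that
\begin{equation}\label{eq:wpi}
\Var_\mu(F)\leq\alpha(s)\,\E(F)+s\,(\osc F)^2
\end{equation}
for all smooth cylinder functions $F$, where $\osc F:=\sup F-\inf F$. A spectral gap is equivalent to the boundedness of $\alpha$.

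For unconditioned Brownian motion the spectral gap is due to Fang \cite{Fa}. The study of the pinned case goes back to Gross \cite{Gr}. When $N$ is a point, Aida \cite{Ai} proved a qualitative property which, by R\"ockner and Wang \cite{RW}, means that $\alpha$ is finite. Eberle proved local Poincar\'e inequalities in \cite{E2}, and showed in \cite{E1} that $\alpha$ can be unbounded in the presence of a suitable stable closed geodesic. Chen, Li and Wu \cite{CLW} obtained $\alpha(s)\leq s^{-o(1)}$ under the assumption of positive Ricci curvature, and a logarithmic Sobolev inequality has recently been proved for loops on the round sphere \cite{Sp}. None of these results determines how large $\alpha$ can be.

The answer involves the length functional. Let $\Omega^L\subset\Omega$ be the set of Lipschitz curves of length at most $L$ and define
\begin{equation}\label{eq:depth}
\Lambda(L):=\inf\{\ell\geq L:\Omega^L\text{ lies in one path component of }\Omega^\ell\},\qquad\kappa:=\limsup_{L\uparrow\infty}\,(\Lambda(L)-L).
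\end{equation}
We call $\kappa$ the \textit{asymptotic depth}. It measures how far a long curve may have to be stretched before it can be shortened, and it is finite by an argument of Nabutovsky and Rotman \cite{NR}. Our main result, Theorem \ref{th:main}, states that
\begin{equation}\label{eq:beta}
\beta(T):=\limsup_{s\downarrow0}\frac{\log\alpha(s)}{\sqrt{2T^{-1}\log(1/s)}}
\end{equation}
is finite for every $T>0$, with no assumption on curvature, and that
\[
\lim_{T\downarrow0}\beta(T)=\kappa.
\]
Theorem \ref{th:generic} shows that this order of growth is typical. For an open and dense set of metrics in the $C^0$ topology, and for every $T>0$, there are $c,C>0$ such that
\[
\exp\left[c\sqrt{\log(1/s)}\right]\leq\alpha(s)\leq\exp\left[C\sqrt{\log(1/s)}\right]
\]
for all small $s$. In particular the failure of the spectral gap found by Eberle is $C^0$-generic. Corollary \ref{cor:decay} gives the corresponding log-normal decay of the Ornstein--Uhlenbeck semigroup.

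The normalization in \eqref{eq:beta} has a simple explanation. The bridge follows a curve of length $L$ with probability about $s=e^{-L^2/2T}$, and stretching the curve by $\kappa$ costs a further factor $e^{-\kappa L/T}$. The principle that barriers determine relaxation times is that of Holley, Kusuoka and Stroock \cite{HKS}. Eberle \cite{E3} studied such small time asymptotics for loop spaces with a fixed discretization. Here $T$ is fixed while $L\uparrow\infty$, and probabilities of order $e^{-L^2/2T}$ must be compared to within a factor $e^{CL}$. A uniform discretization which resolves such rare paths has at least of order $L^2$ vertices. Even with $O(L)$ vertices, counting their positions costs $e^{CL\log L}$. Either loss would hide the effect we wish to measure.

Sections \ref{sec:prelim} and \ref{sec:depth} contain the probabilistic and geometric preliminaries. In Section \ref{sec:reduction} we avoid the first loss, by reducing the problem to a partition with $O(L)$ intervals adapted to the path. The bisection used there follows \cite{E2,CLW}. In Section \ref{sec:upper} we avoid the second, by showing that a set of small capacity must have a substantial part near geodesics, where there are only $e^{CL}$ positions to count. Section \ref{sec:lower} contains the matching lower bound and Section \ref{sec:generic} treats generic metrics and the semigroup.

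\section{The Bridge Space}\label{sec:prelim}

Until Section \ref{sec:generic}, the letters $c$ and $C$ denote positive constants depending only on $M$, $N$ and the small parameters $\delta$ and $\eta$. They do not depend on $T$. Constants which may do so are written $C_T$. The phrase \textit{for large $L$} refers to a threshold which may depend on $T$ but not on the function $F$ under consideration.

\subsection{The Gradient}

A cylinder function is one of the form $F(\omega)=f(\omega_{s_1},\ldots,\omega_{s_k})$ with $f$ smooth. Let $U_t:T_xM\to T_{\omega_t}M$ be stochastic parallel transport. The tangent space at $\omega$ consists of the vector fields $Uh$ with $h\in H^1([0,T];T_xM)$, $h_0=0$ and $U_Th_T\in T_{\omega_T}N$, with norm $\|\dot h\|_{L^2}$. The gradient $DF$ represents $dF$ on this space. Our test functions will come from the following lemma.

\begin{lemma}\label{lem:test}
Let $\phi:=d_\infty(\cdot,E)$ for a non-empty set $E\subset\Omega$ and let $\psi:\mathbb{R}\to[0,1]$ be smooth with $\psi'$ supported in a compact interval $I$. If $\alpha(s)<\infty$ then
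\[
\Var_\mu(\psi(\phi))\leq CT\|\psi'\|_\infty^2\,\alpha(s)\,\mu\{\phi\in I\}+s.
\]
\end{lemma}

\begin{proof}
Replace $E$ by the first $k$ terms of a dense sequence, and the supremum in $d_\infty$ by a maximum over a sufficiently fine finite set of times. This gives functions converging pointwise to $\phi$, each of which is $1$-Lipschitz for the maximum metric on a finite power of $M$. Embedding $M$ in Euclidean space, extending and mollifying, we obtain cylinder functions $\phi_k\to\phi$ with $\sum_i|\nabla_i\phi_k|\leq C$, and hence $|D\phi_k|^2\leq CT$. Apply \eqref{eq:wpi} to $\psi(\phi_k)$ and use dominated convergence.
\end{proof}

\subsection{Short Bridges}

Fix a sufficiently small radius $\rho>0$, depending on $M$ and $N$. We use the following standard facts, for $0<t\leq1$; see \cite{Va}, \cite{Da} and \cite[Chapter~5]{Hs}.
\begin{description}
\item[(K1)] $t\log p_t(a,b)\to-\frac12d^2(a,b)$ uniformly as $t\downarrow0$.
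\item[(K2)] $c\leq t^{m/2}e^{d^2(a,b)/2t}p_t(a,b)\leq C$ if $d(a,b)\leq10\rho$.
\item[(K3)] $e^{-C/t}\leq p_t(a,b)\leq Ct^{-m/2}e^{-cd^2(a,b)/t}$ and $|\nabla_a\log p_t(a,b)|\leq C(d(a,b)/t+t^{-1/2})$.
\item[(K4)] The probability that a Brownian path of duration $t$ has diameter greater than $\delta$ is at most $Ce^{-c/t}$.
\end{description}

\begin{lemma}\label{lem:mid}
Suppose that $d(a,b)\leq\rho$ and that $s,t>0$ are sufficiently small, and set $\sigma:=s\wedge t$. Let $o$ divide the minimal geodesic from $a$ to $b$ in the ratio $s:t$. Then the law of $\omega_s$ under $\mathbb{P}^{a,b;s+t}$ gives mass at most $e^{-c/\sigma}$ to the complement of $B(o,\rho/4)$. Its normalized restriction $\pi$ to $B(o,\rho/2)$ satisfies
\[
\Var_\pi(f)\leq C\int|\nabla f|^2d\pi,\qquad\int\exp\left[c\,d^2(z,o)/\sigma\right]d\pi(z)\leq C.
\]
\end{lemma}

\begin{proof}
The function $V(z):=d^2(a,z)/2s+d^2(z,b)/2t$ has its minimum at $o$. In normal coordinates on $B(o,5\rho)$ its Hessian lies between $c/\sigma$ and $C/\sigma$. Outside that ball $V\geq8\rho^2/\sigma$, whereas $V(o)\leq\rho^2/2\sigma$. The first assertion now follows from (K1). By (K2), $\pi$ is comparable in these coordinates to the strongly log-concave probability measure proportional to $e^{-V}dz$, which gives the other two.
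\end{proof}

We quote two results on pinned Wiener measure, rescaled to the time interval $[0,\tau]$. The first is \cite[Proposition~3.2]{CLW}. If $d(a,b)\leq\rho$ and $\tau$ is sufficiently small then
\begin{equation}\label{eq:clw}
\Var^{a,b;\tau}(F)\leq C\,\mathbb{E}^{a,b;\tau}|DF|^2+Ce^{-c/\tau}\|F\|_\infty^2,
\end{equation}
where the gradient is taken with both ends fixed. The second is the differentiation formula of \cite{E2}, restated as \cite[Lemma~2.3]{CLW}. If $v\in T_aM$ and $h_t:=(1-t/\tau)v$ then
\begin{equation}\label{eq:deriv}
d_a\big(\mathbb{E}^{a,b;\tau}F\big)(v)=\mathbb{E}^{a,b;\tau}[dF(Uh)]-\Cov^{a,b;\tau}(F,\xi),\qquad\xi:=\int_0^\tau\big\langle\dot h_t+\tfrac12U_t^{-1}\Ric U_th_t,dB_t\big\rangle,
\end{equation}
where $B$ is the antidevelopment of the path. By time reversal there is an analogous formula at $b$.

For $|v|=1$ and $\tau\leq1$ we have
\begin{equation}\label{eq:xi}
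\|\xi\|_{L^2}\leq C/\tau.
\end{equation}
Indeed, for $t\geq\tau/2$ the density of $\omega_t$ is at most $e^{C/\tau}p_{\tau-t}(\cdot,b)$. So (K3) and Jensen's inequality give $\mathbb{E}\,d^2(\omega_t,b)\leq C(\tau-t)/\tau$, a bound which is trivial for $t\leq\tau/2$. The drift $U_t^{-1}\nabla\log p_{\tau-t}(\omega_t,b)$ of $B$ therefore has $L^2$ norm at most $C(\tau(\tau-t))^{-1/2}$, and \eqref{eq:xi} follows by integration.

\section{The Depth of the Length Functional}\label{sec:depth}

Every curve in $\Omega^\ell$ is joined within $\Omega^\ell$ to its constant speed parametrization. We call a path of curves a \textit{deformation}, and call its length with respect to $d_\infty$ its \textit{size}.

\begin{lemma}\label{lem:close}
Suppose that $\gamma_0,\gamma_1\in\Omega^\ell$ and $d_\infty(\gamma_0,\gamma_1)\leq\delta\leq\rho$. Then $\gamma_0$ and $\gamma_1$ are joined in $\Omega^{\ell+3\delta}$. If both have constant speed, they are so joined by a deformation through constant speed curves of size at most $C(\ell+1)$.
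\end{lemma}

\begin{proof}
Let $t_*$ maximize $f(t):=\len\gamma_1|_{[0,t]}-\len\gamma_0|_{[0,t]}$. By a \textit{rung} we mean the minimal geodesic between $\gamma_0(t)$ and $\gamma_1(t)$. Starting from $\gamma_0$, proceed in four stages.
\begin{enumerate}
\item Grow a spike along the rung at $t_*$.
\item For $b$ increasing from $t_*$ to $T$, follow $\gamma_1$ on $[t_*,b]$ and $\gamma_0$ elsewhere, crossing by rungs. The length is at most $\len\gamma_0+f(b)-f(t_*)+2\delta$. Then shrink the final rung by moving its endpoint in $N$ to $\gamma_1(T)$, during which its length is at most $2\delta$.
\item For $b$ increasing from $0$ to $t_*$, follow $\gamma_0$ on $[b,t_*]$ and $\gamma_1$ elsewhere. The length is at most $\len\gamma_1+f(b)-f(t_*)+2\delta$.
\item Retract the remaining spike.
\end{enumerate}
Parametrize all these curves at constant speed. If $\gamma_0$ and $\gamma_1$ have constant speed, changing $b$ by $\epsilon T$ moves the rung, and changes the length of each constituent arc, by at most $C\ell\epsilon$. It therefore moves the whole curve by at most $C\ell\epsilon$. The other moves have bounded size.
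\end{proof}

The next lemma is due, for paths with fixed ends, to Nabutovsky and Rotman \cite{NR}; see also \cite[Theorem~4.1]{BMW}.

\begin{lemma}\label{lem:bounded}
The function $\Lambda(L)-L$ is bounded.
\end{lemma}

\begin{proof}
The constant speed curves in $\Omega^L$ form a compact set, so by Lemma \ref{lem:close} each is joined in $\Omega^{L+1}$ to one of finitely many geodesic polygons. The space $\Omega$ is path connected, and inscribing fine polygons in a deformation makes its lengths bounded. Thus $\Lambda(L)<\infty$.

Let $R:=\diam M$. Applying this to loops at $x$, we find $S$ such that every loop of length at most $2R+1$ contracts through loops of length at most $S$. If $\gamma$ is an arc from $x$ of length $R+1$ and $\zeta$ is a minimal geodesic with the same ends, then the homotopy $\gamma\simeq\gamma\zeta^{-1}\zeta\simeq\zeta$ passes through arcs of length at most $S+R$. So any curve of length greater than $R+1$ can be shortened by at least $1$, while being stretched by at most $S$. Repeating this, we reach $\Omega^{R+1}$ within $\Omega^{L+S}$.
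\end{proof}

\begin{lemma}\label{lem:chain}
Let $\ell\geq1$ and $\delta\leq\rho$. Two constant speed curves which are joined in $\Omega^\ell$ are joined in $\Omega^{\ell+\delta}$ by a deformation through constant speed curves of size at most $e^{C\ell}$.
\end{lemma}

\begin{proof}
Inscribe polygons in the given deformation, using one fine partition, and reparametrize. This gives a deformation through constant speed curves of $\Omega^\ell$ whose ends are within $\delta/3$ of the given curves. By sampling at $C\ell$ times, the constant speed curves of $\Omega^\ell$ are covered by $e^{C\ell}$ sets of diameter at most $\delta/3$. Erasing returns to these sets, we obtain a sequence of at most $e^{C\ell}$ such curves, from one given curve to the other, with consecutive distances at most $\delta/3$. Now apply Lemma \ref{lem:close}.
\end{proof}

\section{Reduction to Finite Dimensions}\label{sec:reduction}

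From now on $0<\delta\leq\rho/10$.

\subsection{Adapted Partitions}

For a partition $\PP=\{0=t_0<\cdots<t_J=T\}$ into dyadic subintervals of $[0,T]$, set
\[
\tau_i:=t_i-t_{i-1},\qquad\sigma_i:=\tau_i\wedge\tau_{i+1}\quad(i<J),\qquad\sigma_J:=\tau_J.
\]
Let $A_\PP$ be the event that $\diam\omega([t_{i-1},t_i])\leq\delta$ for every $i$. Call $\PP$ \textit{admissible} if
\[
J\leq KL\qquad\text{and}\qquad L^{-3}\leq\tau_i\leq\delta T/L\quad\text{for all }i,
\]
where $K$ is the constant in the following lemma.

\begin{lemma}\label{lem:partition}
There exists $K\geq2/\delta$, independent of $T$, such that for large $L$ the union of the events $A_\PP$ over admissible $\PP$ has probability at least $1-e^{-L^2/T}$. Each of these events has probability at least $7/8$.
\end{lemma}

\begin{proof}
Let $\tau$ be the largest dyadic length not exceeding $\delta T/L$. Call a dyadic interval $I$ with $|I|\leq\tau$ \textit{bad} if $\diam\omega(I)>\delta$. Starting from the uniform partition of mesh $\tau$, bisect bad intervals until none remains. The minimal bad intervals have disjoint interiors, and every bad interval contains one. So the resulting partition satisfies
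\[
\sum_i\frac1{\tau_i}=\frac T{\tau^2}+3\sum_{I\text{ bad}}\frac1{|I|}\leq\frac T{\tau^2}+6\sum_{I\text{ minimal bad}}\frac1{|I|}.
\]
The law of the first half of the bridge has bounded density with respect to Brownian motion from $x$. The law of the reversed second half has bounded density with respect to Brownian motion started uniformly on $N$. By (K4) and the Markov property, the probability that either half contains a non-overlapping family of bad intervals with $\sum|I|^{-1}\geq R$ is therefore at most
\[
C_T\,e^{-cR/2}\prod_{|I|\leq\tau}\left(1+Ce^{-c/(2|I|)}\right)\leq2C_T\,e^{-cR/2}.
\]
Take $R=4L^2/(cT)$. Outside an event of probability $e^{-L^2/T}$ we then have $\sum\tau_i^{-1}\leq K^2L^2/T$. This implies $\tau_i\geq L^{-3}$ and, by the Cauchy--Schwarz inequality, $J\leq KL$. Taking instead $R=1/\tau$ shows that with probability at least $7/8$ there is no bad interval.
\end{proof}

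A dyadic partition is the set of leaves of a binary tree. So there are at most $4^{KL}$ admissible partitions. Walking once around the tree shows also that
\begin{equation}\label{eq:tree}
\sum_{i<J}\left|\log_2(\tau_{i+1}/\tau_i)\right|\leq4J.
\end{equation}

\subsection{Averaging over the Small Scales}

Fix an admissible partition. The \textit{skeleton} of $\omega$ is the point $\bx=(\omega_{t_1},\ldots,\omega_{t_J})$ of $\X:=M^{J-1}\times N$. Denote its law by $\nu$, set $x_0:=x$ and define
\[
\X_\delta:=\{\bx\in\X:d(x_{i-1},x_i)\leq\delta\text{ for all }i\}.
\]
For a cylinder function $F$ we write $\E_L(F):=\E(F)+\exp[-L^{5/2}]$.

The error in \eqref{eq:clw} at time scale $1/L$ is much larger than the probabilities which concern us. So we use that inequality only at time scale $L^{-3}$, and return to $\PP$ by truncated averages which create no further additive error.

\begin{proposition}\label{prop:average}
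For large $L$ and any cylinder function $F$ with values in $[0,1]$, there is a $C^1$ function $G$ on $\X_\rho$ such that
\begin{equation}\label{eq:average}
\int_{\X_\rho}|\nabla G|^2d\nu\leq e^L\E_L(F),\qquad\int_{A_\PP}|F-G|^2d\mu\leq e^L\E_L(F).
\end{equation}
Moreover, $G(\bx)$ is the mean of $F$ under a probability measure bounded by $2\mu(\,\cdot\,|\bx)$.
\end{proposition}

\begin{proof}
Let $\tau_*$ be the smallest dyadic length which is at least $L^{-3}$. Set $\PP_0:=\PP$ and obtain $\PP_{k+1}$ from $\PP_k$ by bisecting every interval longer than $\tau_*$. Then $\PP_q$ is uniform of mesh $\tau_*$ for some $q\leq C\log L$. For a skeleton $\bx$ of $\PP_k$ with steps at most $\rho$, put
\[
e_k(\bx):=\mathbb{E}\left[|DF|^2\,\big|\,\bx\right]+\exp[-L^{5/2}].
\]

Set $G_q(\bx):=\mathbb{E}[F|\bx]$. Given $\bx$, the pieces of the path are independent bridges, and their tangent spaces are orthogonal subspaces of that of $\Omega$. So \eqref{eq:clw} gives $\Var(F|\bx)\leq Ce_q(\bx)$. To differentiate $G_q$ at one vertex in a unit direction, apply \eqref{eq:deriv} on the adjacent intervals. The resulting vector field belongs to the tangent space of $\Omega$, also for the last vertex, and has squared norm at most $2/\tau_*$. Together with \eqref{eq:xi} this gives $|\nabla G_q|^2\leq L^Ce_q$.

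Now let $\bx$ be a skeleton of $\PP_k$ with steps at most $\rho$, and let $\mathbf{z}=(z_j)$ denote the new vertices in $\PP_{k+1}$. Let $\pi_\bx$ be the product of the measures given by Lemma \ref{lem:mid}, centred at the midpoints $o_j$. On its support $(\bx,\mathbf{z})$ again has steps at most $\rho$. Choose a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\rho/4]$ and vanishing on $[\rho/3,\infty)$. Let $\tilde\pi_\bx$ be the probability measure proportional to $\prod_j\chi^2(d(z_j,o_j))\,\pi_\bx$ and define
\[
G_k(\bx):=\int G_{k+1}(\bx,\mathbf{z})\,d\tilde\pi_\bx(\mathbf{z}).
\]
There are at most $TL^3$ new vertices. So, by Lemma \ref{lem:mid}, both $\pi_\bx$ and $\tilde\pi_\bx$ are bounded by $1+1/L$ times the true conditional law of $\mathbf{z}$, and $\tilde\pi_\bx\leq2\pi_\bx$. By (K3), the logarithmic derivative in $\bx$ of the density of $\tilde\pi_\bx$ has norm at most $L^C$ in $L^2(\tilde\pi_\bx)$. This is where the square on $\chi$ is used. Since that derivative has mean zero, and Poincar\'e inequalities tensorize, we obtain
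\[
|\nabla G_k|^2\leq4\int|\nabla G_{k+1}|^2d\pi_\bx+L^C\Var_{\pi_\bx}(G_{k+1})\leq L^C\int|\nabla G_{k+1}|^2d\pi_\bx.
\]
By induction, $|\nabla G_k|^2\leq L^{C(q+1)}e_k\leq e^{L/2}e_k$ for every $k$. With $G:=G_0$ this proves the first inequality in \eqref{eq:average}. The last assertion holds because $(1+1/L)^q\leq2$.

On $A_\PP$ every new vertex lies in its ball $B(o_j,\rho/2)$. Also
\[
\int|G_{k+1}-G_k|^2d\pi_\bx\leq3\Var_{\pi_\bx}(G_{k+1})\leq Ce^{L/2}e_k(\bx).
\]
Hence $\int_{A_\PP}|G_{k+1}-G_k|^2d\mu\leq Ce^{L/2}\E_L(F)$. Combining these $q$ bounds with the one on $\Var(F|\bx)$ proves the second inequality.
\end{proof}

\subsection{Cells}

The \textit{energy} of a skeleton is $H(\bx):=\sum_id^2(x_{i-1},x_i)/2\tau_i$. Its geodesic polygon has length at most $\sqrt{2TH(\bx)}$, and the skeleton of a constant speed curve of length $\ell$ has energy at most $\ell^2/2T$. By (K2) and \eqref{eq:tree}, for large $L$ the density of $\nu$ on $\X_\rho$ satisfies
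\begin{equation}\label{eq:density}
e^{-CL}\leq v\,e^{H(\bx)}\frac{d\nu}{d\bx}\leq e^{CL},\qquad v:=\sigma_J^{n/2}\prod_{i<J}\sigma_i^{m/2}.
\end{equation}
For $\bc\in\X_{2\delta}$ define the \textit{cell} $Q(\bc):=\prod_iB(c_i,2\sqrt{\sigma_i})$, the last ball being taken in $N$. Let $Q'(\bc)$ be the product of the balls of half these radii, and let $\langle G\rangle_\bc$ be the mean of $G$ on $Q(\bc)$ with respect to $\nu$.

\begin{lemma}\label{lem:cell}
For large $L$ we have $Q(\bc)\subset\X_\rho$ and
\[
\nu(Q'(\bc))\geq e^{-H(\bc)-CL},\qquad\int_{Q(\bc)}|G-\langle G\rangle_\bc|^2d\nu\leq e^{CL}\int_{Q(\bc)}|\nabla G|^2d\nu.
\]
\end{lemma}

\begin{proof}
Use normal coordinates at each $c_i$. Since $\sigma_{i-1},\sigma_i\leq\tau_i$, Taylor's formula shows that $H-H(\bc)$ differs on $Q(\bc)$ from a linear function by at most $CJ$. The first bound follows from \eqref{eq:density} and Jensen's inequality. Up to a factor $e^{CL}$, the restriction of $\nu$ to $Q(\bc)$ is proportional to a product of log-linear measures on Euclidean balls of radius at most $1$. Log-concave measures on such balls have bounded Poincar\'e constants \cite{Bo}, which gives the second bound.
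\end{proof}

For each $i$, partition the $i$th factor of $\X$ into Borel sets of diameter at most $\sqrt{\sigma_i}$, in such a way that any set of diameter $\lambda\sqrt{\sigma_i}$ meets at most $C(1+\lambda)^m$ of them. Call a product of such sets a \textit{box}. There are at most $e^{CL\log L}$ boxes, but far fewer lie near geodesics. For $\bx\in\X_\delta$ and $0<i<J$, let $o_i$ divide the minimal geodesic from $x_{i-1}$ to $x_{i+1}$ in the ratio $\tau_i:\tau_{i+1}$, and set
\[
Y_i(\bx):=d^2(x_i,o_i)/\sigma_i.
\]

\begin{lemma}\label{lem:count}
For each $A>0$ there is a constant $C_A$, independent of $T$, such that for large $L$ the set $\{\bx\in\X_\delta:\sum_iY_i\leq AL\}$ meets at most $e^{C_AL}$ boxes.
\end{lemma}

\begin{proof}
The integers $k_i:=1+\lfloor\sqrt{Y_i}\rfloor$ have sum at most $(A+K)L$, so there are at most $2^{(A+K)L}$ possibilities for them. Fix one. Let $\lambda_i$ be the largest ratio between any two of $\tau_{i-1},\ldots,\tau_{i+2}$, omitting undefined terms. We have
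\[
x_{i+1}=\exp_{x_{i-1}}\left((1+\tau_{i+1}/\tau_i)\exp_{x_{i-1}}^{-1}o_i\right),
\]
where the vector in parentheses has length at most $2\delta$. So once the sets containing $x_{i-1}$ and $x_i$ are known, $x_{i+1}$ is confined to a set of diameter at most
\[
C\lambda_i\left(\sqrt{\sigma_{i-1}}+k_i\sqrt{\sigma_i}\right)\leq C\lambda_i^2k_i\sqrt{\sigma_{i+1}},
\]
where $\sigma_0:=0$. There are at most $L^C$ choices for the first set, and hence at most $L^C\prod_iC(\lambda_i^2k_i)^m$ boxes. Finally $\prod\lambda_i\leq C^J$ by \eqref{eq:tree}, and $\prod k_i\leq e^{(A+K)L}$.
\end{proof}

\section{The Capacity Estimate}\label{sec:upper}

For $0<r\leq1/2$ let $\capa(r)$ be the infimum of $\E(F)$ over all cylinder functions $F$ with values in $[0,1]$ such that $\mu\{F=1\}\geq r$ and $\mu\{F=0\}\geq1/2$.

\begin{theorem}\label{th:capacity}
For each small $\delta>0$ there exists $C$, independent of $T$, such that for large $L$ we have
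\[
\capa\left(e^{-L^2/2T}\right)\geq\exp\left[-\frac{(\Lambda(L+CT)+2\delta)^2}{2T}-CL\right].
\]
\end{theorem}

\begin{proof}
Set $r:=e^{-L^2/2T}$ and let $F$ be as in the definition of $\capa(r)$. By Lemma \ref{lem:bounded}, $\exp[-L^{5/2}]$ is negligible compared to the asserted bound. It therefore suffices to prove that bound for $\E_L(F)$. We may assume
\begin{equation}\label{eq:small}
\E_L(F)\leq re^{-C_1L},
\end{equation}
for a constant $C_1$ as large as is needed below, since otherwise there is nothing to prove. None of the constants in Steps 1--3 depends on $C_1$.

\medskip
\textit{Step 1: choice of a level and a partition.} Set $h:=L^{-2}$. There exists $a\in[3/4,1]$ such that
\begin{equation}\label{eq:level}
\mu\{F\geq a-3h\}\leq e^Lu,\qquad\text{where }u:=\mu\{F\geq a\}\geq r.
\end{equation}
Otherwise, descending from $1$ in steps of $3h$, we would find a set of measure at least $re^{L^3/12}>1$. By Lemma \ref{lem:partition} there is an admissible partition $\PP$ with $\mu(\{F\geq a\}\cap A_\PP)\geq4^{-KL}u/2$. Let $G$ be given by Proposition \ref{prop:average} and set
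\[
S:=\{\bx\in\X_\delta:G\geq a-h\},\qquad S_0:=\{\bx\in\X_\delta:G\leq1/10\}.
\]
By \eqref{eq:average}, \eqref{eq:small} and Chebyshev's inequality, we have $\nu(S)\geq4^{-KL}u/4$ and $\nu(S_0)\geq1/4$.

\medskip
\textit{Step 2: half of $S$ lies near geodesics.} We resample alternate vertices, as in Birkhoff's curve shortening process. Let $O$ be the set of odd, or of even, indices in $\{1,\ldots,J-1\}$, and let $\bx'$ denote the coordinates with index outside $O$. Given $\bx'$, the coordinates indexed by $O$ are independent. For $\bx'$ in the projection of $\X_\delta$, let $\pi_{\bx'}$ be the product of their restricted laws from Lemma \ref{lem:mid}. Its support lies in $\X_\rho$ and contains the fibre of $\X_\delta$ over $\bx'$. On that support,
\[
\nu(\,\cdot\,|\bx')\leq\pi_{\bx'}\leq2\nu(\,\cdot\,|\bx').
\]
Let $W$ be the set of those $\bx'$ for which $\int G\,d\pi_{\bx'}\geq a-2h$. The Poincar\'e inequality for $\pi_{\bx'}$, with \eqref{eq:average} and \eqref{eq:small}, gives
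\[
\nu(S\cap\{\bx'\notin W\})\leq Ch^{-2}e^L\E_L(F)\leq\nu(S)/8.
\]
On the other hand, $\int G\,d\pi_{\bx'}$ is the mean of $F$ under a probability measure bounded by $4\mu(\,\cdot\,|\bx')$. Since $F\leq1$, it follows that $\mu(F\geq a-3h\,|\,\bx')\geq h/4$ on $W$. Thus $\nu\{\bx'\in W\}\leq4h^{-1}e^Lu$, by \eqref{eq:level}. The exponential moment in Lemma \ref{lem:mid} now yields
\[
\nu\Big\{\bx\in\X_\delta:\bx'\in W,\ \sum_{i\in O}Y_i>AL/2\Big\}\leq C^Je^{-cAL/2}\cdot4h^{-1}e^Lu\leq\nu(S)/8
\]
for a suitable constant $A$, independent of $T$. Using both parities, we see that $S_1:=S\cap\{\sum Y_i\leq AL\}$ has measure at least $\nu(S)/2$.

\medskip
\textit{Step 3: two cells.} By Lemma \ref{lem:count} there is a box $R$ with $\nu(S_1\cap R)\geq re^{-CL}$. Since $R$ has volume at most $C^Jv$, it follows from \eqref{eq:density} that some $\bc^1\in S_1\cap R$ satisfies
\[
H(\bc^1)\leq L^2/2T+CL\leq(L+CT)^2/2T.
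\]
We have $R\subset Q(\bc^1)$ and $G\geq7/10$ on $S_1$. So Lemma \ref{lem:cell}, \eqref{eq:average} and \eqref{eq:small} imply $\langle G\rangle_{\bc^1}\geq3/5$. Some box also meets $S_0$ in measure at least $e^{-CL\log L}\geq r$. The same argument therefore gives $\bc^0\in S_0$ which satisfies the same energy bound and has $\langle G\rangle_{\bc^0}\leq1/5$.

\medskip
\textit{Step 4: a chain of cells.} Put $\ell:=\Lambda(L+CT)+2\delta$, so that $\ell\leq2L$ by Lemma \ref{lem:bounded}. We claim that $\bc^0$ and $\bc^1$ are joined in $\X_{2\delta}\cap\{H\leq\ell^2/2T\}$ by a path of length at most $e^{CL}$.

Let $d_i$ be the steps of either skeleton and let $\lambda:=\sum d_i\leq L+CT$. Slide the vertices along its polygon so that the gaps in arclength are $(1-s)d_i+s\lambda\tau_i/T$ for $s\in[0,1]$. The steps remain at most $2\delta$ and, by convexity, the energy never exceeds its initial value. We arrive at the skeleton of a constant speed curve in $\Omega^{L+CT}$. By \eqref{eq:depth} and Lemma \ref{lem:chain}, the two curves so obtained are joined in $\Omega^\ell$ by a deformation through constant speed curves of size at most $e^{CL}$. Their skeletons have steps at most $2L\tau_i/T\leq2\delta$. This proves the claim.

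Choose at most $e^{CL}$ points along this path, with consecutive distances at most $L^{-2}$. If $\bc$ and $\tilde\bc$ are consecutive then $Q'(\bc)\subset Q(\bc)\cap Q(\tilde\bc)$, because $\sigma_i\geq L^{-3}$. So Lemma \ref{lem:cell} and \eqref{eq:average} give
\[
|\langle G\rangle_\bc-\langle G\rangle_{\tilde\bc}|^2\leq e^{\ell^2/2T+CL}\,\E_L(F).
\]
Summing along the chain, we conclude that $(2/5)^2\leq e^{\ell^2/2T+CL}\E_L(F)$.
\end{proof}

\section{Lower Bound and Asymptotic Relation}\label{sec:lower}

For the opposite inequality we need the probability of following a given curve, and that of following no curve of a given length. Both are required to within a factor $e^{CL}$.

\begin{lemma}\label{lem:tube}
Let $0<\eta\leq\rho$. For large $L$, every constant speed curve $\gamma\in\Omega^L$ satisfies
\[
\mu\{d_\infty(\omega,\gamma)<\eta\}\geq\exp\left[-L^2/2T-CL\right].
\]
\end{lemma}

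\begin{proof}
Take $\delta=\eta/10$ and the coarsest uniform admissible partition. If $\bc$ is the skeleton of $\gamma$ then $\nu(Q'(\bc))\geq e^{-L^2/2T-CL}$, by Lemma \ref{lem:cell}. Skeletons in $Q'(\bc)$ have steps at most $2\delta$. If $d(a,b)\leq2\delta$ then, by the strong Markov property, a bridge from $a$ to $b$ of duration $\tau$ leaves $B(a,6\delta)$ with probability at most
\[
\sup\{p_s(z,b):s\leq\tau,\ d(z,b)\geq4\delta\}/p_\tau(a,b).
\]
By (K1) this is less than $1/2$ for small $\tau$. So, given a skeleton in $Q'(\bc)$, the path stays within $8\delta$ of $\gamma$ with probability at least $2^{-J}$.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $0<\eta\leq\rho$. For large $L$ we have
\[
\mu\{d_\infty(\omega,\Omega^L)>\eta\}\leq\exp\left[-(L-\eta)^2/2T+CL\right].
\]
\end{lemma}

\begin{proof}
Take $\delta=\eta/10$ and cover $M$ by finitely many closed balls of diameter at most $\delta$. Fix an admissible partition and balls $B_1,\ldots,B_{J-1}$ from the cover. There are at most $e^{CL}$ such choices. So by Lemma \ref{lem:partition} it suffices to treat paths in $A_\PP$ with $\omega_{t_i}\in B_i$ for $0<i<J$.

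Let $z_i\in B_i$ minimize $\lambda:=\sum_{i=2}^{J-1}d(z_{i-1},z_i)$. The polygon through $x,z_1,\ldots,z_{J-1},\omega_T$ is within $5\delta$ of $\omega$ and has length at most $\lambda+4\delta$. We may therefore assume $\lambda\geq L-\eta$.

Define $1$-Lipschitz functions by $\psi_1:=d(\cdot,B_1)$ and $\psi_i:=\min_{z\in B_i}(\psi_{i-1}(z)+d(z,\cdot))$. Then $\psi_i=\psi_{i-1}$ on $B_i$, and $\psi_{J-1}\geq\lambda$. Set $u_1:=\mathbf{1}_{B_1}$ and $u_i:=\mathbf{1}_{B_i}e^{\tau_i\triangle/2}u_{i-1}$. Davies' inequality \cite{Da} states that
\[
\|e^{a\psi}e^{t\triangle/2}u\|_2\leq e^{a^2t/2}\|e^{a\psi}u\|_2
\]
for any $1$-Lipschitz $\psi$ and $a\geq0$. Iterating it gives $e^{a\lambda}\|u_{J-1}\|_2\leq Ce^{a^2T/2}$. The heat kernels on the first and last intervals are bounded by $L^C$. So the probability that $\omega_{t_i}\in B_i$ for all $0<i<J$ is at most $C_TL^Ce^{a^2T/2-a\lambda}$. Now choose $a=\lambda/T$.
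\end{proof}

We can now prove the main result.

\begin{theorem}\label{th:main}
Suppose that $M$ is a closed, connected and simply connected Riemannian manifold, that $N$ is a closed connected embedded submanifold of positive codimension and that $x\in M$. Define $\alpha$, $\kappa$ and $\beta$ by \eqref{eq:wpi}, \eqref{eq:depth} and \eqref{eq:beta}. Then for each $\epsilon>0$ there is a constant $C_\epsilon$ such that
\[
|\beta(T)-\kappa|\leq\epsilon+C_\epsilon T
\]
for all $T>0$. In particular $\beta(T)\to\kappa$ as $T\downarrow0$, and for every $T>0$ we have
\[
\alpha(s)\leq\exp\left[C_T\sqrt{\log(1/s)}\right]
\]
for all $s\in(0,1/2]$.
\end{theorem}

\begin{proof}
We pass from capacities to \eqref{eq:wpi} by truncation, as in \cite{BCR}. Set $a(s):=\sup_{s\leq r\leq1/2}r/\capa(r)$. This is finite by Theorem \ref{th:capacity}, since $\capa$ is non-decreasing. Suppose that $F$ has median $0$ and $\osc F\leq1$. Let $\psi:\mathbb{R}\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and put $F_j:=\psi(2^{j+1}F-1)$. Then $\mu\{F\geq2^{-j}\}\leq s+a(s)\E(F_j)$, and the gradients $DF_j$ are non-zero on disjoint sets. Therefore
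\[
\int F_+^2\,d\mu\leq\sum_{j\geq1}4^{1-j}\mu\{F\geq2^{-j}\}\leq\tfrac43s+Ca(s)\E(F).
\]
The same holds for $F_-$, so $\alpha(3s)\leq Ca(s)$. For $r=e^{-L^2/2T}$ and large $L$ we have $\Lambda(L+CT)\leq L+CT+\kappa+\delta$, so Theorem \ref{th:capacity} gives
\[
\log\frac r{\capa(r)}\leq\frac LT(\kappa+3\delta+CT)+C_T.
\]
Since $L/T=\sqrt{2T^{-1}\log(1/r)}$, it follows that $\beta(T)\leq\kappa+3\delta+CT$.

As $\alpha$ is non-increasing and positive for small $s$, we have $\beta(T)\geq0$. So for the lower bound we may assume $\kappa>\delta$. Take a large $L$ with $\Lambda(L)>L+\delta$, and put $\ell:=\Lambda(L)-\delta/2$ and $\eta:=\delta/100$. There are constant speed curves $\gamma_0,\gamma_1\in\Omega^L$ in different path components of $\Omega^{\ell+\delta/4}$. Let $E$ be the intersection of $\Omega^\ell$ with the component of $\gamma_0$, and let $\phi:=d_\infty(\cdot,E)$. By Lemma \ref{lem:close} we have $\phi\geq8\eta$ on $\Omega^\ell\setminus E$, and in particular at $\gamma_1$. Hence
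\[
\{2\eta\leq\phi\leq6\eta\}\subset\{d_\infty(\cdot,\Omega^\ell)>\eta\}.
\]
If $\mu\{\phi\geq4\eta\}\geq1/2$, choose a cutoff $\psi$ equal to $1$ on $(-\infty,2\eta]$ and to $0$ on $[4\eta,\infty)$. Otherwise choose $\psi$ equal to $0$ on $(-\infty,4\eta]$ and to $1$ on $[6\eta,\infty)$. In either case $\psi(\phi)$ vanishes with probability at least $1/2$ and, by Lemma \ref{lem:tube}, equals $1$ with probability at least $r:=e^{-L^2/2T-CL}$. Its variance is thus at least $r/2$. Lemmas \ref{lem:test} and \ref{lem:tail} now give
\[
\log\alpha(r/4)\geq\frac{(\Lambda(L)-\delta)^2-L^2}{2T}-CL-C_T.
\]
Letting $L\uparrow\infty$ along a sequence with $\Lambda(L)-L\to\kappa$, we obtain $\beta(T)\geq\kappa-\delta-CT$.
\end{proof}

\section{Generic Metrics and Convergence to Equilibrium}\label{sec:generic}

In this section constants may depend on $T$.

\subsection{Optimality of the Rate}

If $\kappa>0$ then Theorem \ref{th:main} shows that the rate is attained for small $T$. For generic metrics a local argument, of Peierls type, gives this for every $T$.

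\begin{theorem}\label{th:generic}
Fix the manifolds $M$ and $N$ and the point $x$ as in Theorem \ref{th:main}. There is a set of smooth metrics on $M$, open and dense in the $C^0$ topology, for which $\kappa>0$ and for which the following holds. For every $T>0$ there exists $c>0$ such that
\[
\alpha(s)\geq\exp\left[c\sqrt{\log(1/s)}\right]
\]
for all sufficiently small $s$.
\end{theorem}

\begin{proof}
\textit{Step 1: a shallow channel.} Fix a metric $g$ and $0<\epsilon<1/10$. Choose a smooth embedded circle $\Gamma$ which passes through $x$ and meets $N$ orthogonally at some point $y$. Let $r_\Gamma$ be the $g$-distance to $\Gamma$. On the tube $\mathcal{U}:=\{r_\Gamma\leq w\}$, let $\theta$ be the arclength parameter of the nearest point of $\Gamma$, and let $N_y$ be the component of $y$ in $N\cap\mathcal{U}$. As $w\downarrow0$ we have $|d\theta|_g=1+O(w)$. By orthogonality, $N_y$ is a disc on which $\theta-\theta(y)=O(w^2)$.

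Fix a small $w$ and put $w_0:=\epsilon w/400$. Multiply lengths by a smooth function with values in $[1-\epsilon,1]$ which equals $1-\epsilon$ on $\Gamma$ and $1$ on $\{r_\Gamma\geq w_0\}$. From now on give $M$ any smooth metric whose norm differs from this modified norm by a factor strictly between $1-\epsilon/10$ and $1+\epsilon/10$. As $g$ and $\epsilon$ vary, these metrics form an open and dense set. For each of them, $|dr_\Gamma|\leq2$ and $|d\theta|<2$ on $\mathcal{U}$, while
\begin{equation}\label{eq:channel}
|d\theta|<(1-\epsilon/5)^{-1}\quad\text{where }r_\Gamma\geq w_0,\qquad|\partial_\theta|\leq1-4\epsilon/5\quad\text{along }\Gamma.
\end{equation}

To avoid boundaries, embed $\mathcal{U}$ in $M':=\Gamma\times\mathbb{S}^{m-1}$ so that $\theta$ is the first coordinate. This is possible since $M$ is orientable. Set $r_\Gamma:=w$ on $M'\setminus\mathcal{U}$ and extend the metric to $M'$ so that the bounds on $|d\theta|$ persist. For a path in $M'$ let $\Theta$ be the total change of $\theta$. When the endpoint is free to move in $N_y$, we compute $\Theta$ after continuing the path within $N_y$ to $y$. Paths from $x$ to $N_y$ then fall into classes $k\in\mathbb{Z}$, on which $\Theta$ takes the values $\Theta_k$ of an arithmetic progression.

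Consider an arc in $\{r_\Gamma\geq w_0\}$ which starts on $\{r_\Gamma=w_0\}$, reaches $\{r_\Gamma\geq w/4\}$, and ends either on $\{r_\Gamma=w_0\}$ or on $N_y$. If $\theta$ changes along it by $\Delta$, then its length is at least
\[
\max\{(1-\epsilon/5)|\Delta|,\,w/10\}\geq(1-4\epsilon/5)|\Delta|+\epsilon w/20.
\]
Replace it by an arc which goes radially to $\Gamma$, follows $\Gamma$, and then either returns radially to the old endpoint or stops at $y$. This preserves $\Theta$, and the new arc has length at most $(1-4\epsilon/5)|\Delta|+4w_0+O(w^2)$. Thus
\begin{equation}\label{eq:surgery}
\text{removing such an excursion saves at least }b:=\epsilon w/30\text{ in length.}
\end{equation}

Let $\ell_k$ be the infimum of the lengths of curves of class $k$ in $\mathcal{U}$. Then $\ell_k\to\infty$ as $k\to\infty$. For large $k$, take such a curve of length $L\leq\ell_k+b/2$. Any deformation of it in $\Omega$ to a fixed curve of class $0$ in $\mathcal{U}$ must reach $\{r_\Gamma=w/2\}$ while still in $\mathcal{U}$ and of class $k$. So \eqref{eq:surgery} gives $\Lambda(L)\geq L+b/2$, and $\kappa\geq b/2$.

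\medskip
\textit{Step 2: excursions are rare.} Let $\mathbb{Q}$ be the law of the Brownian bridge in $M'$ from $x$ to $N_y$, tilted by $e^{a\Theta}$. Here $a:=S/t$ and $t:=T/J$, where $J$ is a large integer and the constant $S$ will be fixed shortly. We claim that
\begin{equation}\label{eq:peierls}
\mathbb{Q}\{r_\Gamma\geq w/2\text{ at some time in }[jt,(j+1)t]\}\leq e^{-c/t},\qquad0\leq j<J.
\end{equation}
Form a block from this interval and its neighbours, so that the block has duration $qt$ with $q\in\{2,3\}$. Condition on the path outside the block. The conditional law is a mixture of bridges on the cyclic cover $\mathbb{R}\times\mathbb{S}^{m-1}$, weighted by $e^{S\Theta/t}$ times the heat kernel of the cover. When $j=J-1$ the endpoint is integrated over $N_y$. The associated action is
\[
I(\gamma):=\frac12\int_0^q|\dot\gamma|^2-S\,\Theta(\gamma).
\]

A minimizer of $I$ has constant speed and is shortest among curves with the same end conditions and the same $\Theta$. Comparison with a curve which follows $\Gamma$ gives $\min I\leq-S^2/2$ for large $S$. So a minimizer has $\Theta\geq S/2$, and hence length at least $S/4$. By \eqref{eq:channel}, any subarc of it in $\{r_\Gamma\geq w_0\}$ has length $\lambda$ satisfying
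\[
\lambda\leq C+\frac{1-4\epsilon/5}{1-\epsilon/5}\,\lambda,
\]
so $\lambda$ is bounded independently of $S$. We can therefore fix $S$ so that every minimizer visits $\{r_\Gamma<w_0\}$ during each of its $q$ unit intervals. By \eqref{eq:surgery}, it then stays in $\{r_\Gamma<w/4\}$ during the interval corresponding to $[jt,(j+1)t]$. For $j=0$ this uses $x\in\Gamma$, and for $j=J-1$ it uses the case of \eqref{eq:surgery} with a free endpoint. By compactness there is $c_0>0$, independent of the conditioning, such that any curve which meets $\{r_\Gamma\geq w/3\}$ during that interval has action at least $\min I+c_0$.

What remains is the large deviation upper bound for bridges \cite{H90}, which we check uniformly in the endpoints. The estimates (K1), on compact sets, (K4) and the Gaussian upper bound all hold on the cover. By the last of these, lifts of the endpoint outside a fixed bounded set have total conditional probability at most $e^{-c/t}$. Divide each interval of the block into $P$ equal parts. If $P$ is fixed large enough then (K4), applied on each half of the block as in Lemma \ref{lem:partition}, shows that the path has diameter at most $w/100$ on every part, except with conditional probability $e^{(C-cP)/t}\leq e^{-1/t}$. Outside these exceptional events, a visit to $\{r_\Gamma\geq w/2\}$ forces $r_\Gamma\geq w/3$ at one of $P+1$ fixed times. By (K1), each of these events has conditional probability at most $e^{-(c_0-o(1))/t}$. This proves \eqref{eq:peierls}.

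\medskip
\textit{Step 3: a test function.} Let $E_k$ be the set of paths of class $k$ which stay in $\{r_\Gamma<w/2\}$. Let $Z_k$ and $Z'_k$ be the measures of $E_k$ and of the rest of class $k$ under the untilted bridge in $M'$. Summing \eqref{eq:peierls} over $j$ gives
\[
\sum_ke^{a\Theta_k}Z'_k\leq e^{-ca}Z,\qquad\text{where }Z:=\sum_ke^{a\Theta_k}Z_k\geq c.
\]
Since $Z_k\leq Ce^{-ck^2}$, there is some $k$ with $|k|\leq Ca$ and $e^{a\Theta_k}Z_k\geq Z/(Ca)$. For this $k$ we have
\[
Z_k\geq e^{-Ca^2},\qquad Z'_k\leq Ca\,e^{-ca}Z_k.
\]
On paths in the interior of $\mathcal{U}$ which end in $N_y$, the bridge measures of $M$ and $M'$ are proportional. For a small fixed $\eta$, any path of $\Omega$ within $2\eta$ of $E_k$ is of this kind and has class $k$. Apply Lemma \ref{lem:test} to $E_k$, with $\psi$ equal to $1$ on $(-\infty,\eta]$ and to $0$ on $[2\eta,\infty)$. The test function vanishes on paths which leave $\mathcal{U}$, so its variance is at least $cZ_k$. Hence $cZ_k\leq C\alpha(s)Z'_k+s$ for all $s$, and so $\alpha(e^{-Ca^2})\geq e^{ca}$, with new constants. Since $a=SJ/T$ for an arbitrary large integer $J$, and $\alpha$ is non-increasing, the theorem follows.
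\end{proof}

\subsection{The Ornstein--Uhlenbeck Semigroup}

The form $\E$ is closable. For fixed endpoints this follows from Driver's integration by parts formula \cite{Dr}. In general, suppose that $F_k\to0$ and $DF_k\to Z$ in $L^2(\mu)$. Conditioning on the endpoint shows that $Z$ is orthogonal to every $Uh$ with $h_T=0$. For a smooth vector field $Y$ on $N$, put $V_t:=(t/T)U_tU_T^{-1}Y(\omega_T)$. Formula \eqref{eq:deriv} at the terminal point, with integration by parts on $N$, gives $|\int d(F_kG)(V)\,d\mu|\leq C\|F_kG\|_2$ for each cylinder function $G$. Thus $\langle Z,V\rangle=0$, and so $Z=0$.

Let $P_t$ be the symmetric Markov semigroup of the closure and define
\[
\Xi(t):=\sup\{\Var_\mu(P_tF):\osc F\leq1\}.
\]

\begin{corollary}\label{cor:decay}
Under the assumptions of Theorem \ref{th:main} we have
\[
\limsup_{t\uparrow\infty}\frac{\log\Xi(t)}{\log^2t}=-\frac T{2\beta(T)^2}\in[-\infty,0).
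\]
For the metrics of Theorem \ref{th:generic} we have $\exp[-C\log^2t]\leq\Xi(t)\leq\exp[-c\log^2t]$ for all large $t$.
\end{corollary}

\begin{proof}
We argue as in \cite{RW}. By truncation, \eqref{eq:wpi} extends to bounded functions in the domain of the closure. If $\osc F\leq1$ then $f(t):=\Var_\mu(P_tF)$ satisfies $f'\leq-2(f-s)/\alpha(s)$, and hence
\[
\Xi(t)\leq e^{-2t/\alpha(s)}+s.
\]
For $\beta'>\beta(T)$ take $s=\exp[-T\log^2t/(2\beta'^2)]$. Then $\alpha(s)\leq t^{1-c}$ for large $t$, so $\Xi(t)\leq2s$. Conversely, suppose $\alpha(s)>t$. Then there is $F$ with $\osc F=1$ and $\Var_\mu(F)>t\E(F)+s$. The spectral theorem and Jensen's inequality give
\[
\Xi(t)\geq\Var_\mu(F)\exp\left[-2t\E(F)/\Var_\mu(F)\right]\geq e^{-2}s.
\]
Both lower bounds follow, from \eqref{eq:beta} and Theorem \ref{th:generic} respectively.
\end{proof}

\subsection{Further Applications}

If $M$ has finite fundamental group, each component of $\Omega$ lifts to the space of paths in the universal cover from a lift of $x$ to a component of the preimage of $N$. So Theorem \ref{th:main} and Corollary \ref{cor:decay} apply to each component, viewed in this way.

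Theorem \ref{th:main} also gives a geometric obstruction to the spectral gap, which needs no assumption on curvature. If the gap holds for a sequence of times $T\downarrow0$ then $\kappa=0$, meaning that the depths of the local minima of length tend to zero as their lengths tend to infinity.

Two questions remain. We have identified $\beta(T)$ only up to an error which vanishes with $T$, and we do not have a formula for it at fixed $T$. When $\beta(T)=0$, our estimates do not decide whether $\alpha$ is bounded.

\end{document}
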